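\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\OO}{\mathcal O}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\title{Ballistic transport is equivalent to absolutely continuous spectrum for quantum particles in a random potential on regular tree graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a quantum particle in an ergodic random potential on a regular tree we prove that the distance travelled, divided by the time, converges for almost every potential and without time averaging. On the absolutely continuous ($ac$) subspace the limit is an explicit positive function of the energy, and on the singular subspace it is zero. No independence, regularity or moments of the potential are needed. The result extends to unimodular random trees of bounded degree with at least two ends, among them $\Z$. For the Anderson model on the Bethe lattice with a bounded single-site density the speed is continuous in the energy, so it tends to zero at every mobility edge.
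\end{abstract}

\section{Introduction}

Aizenman and Warzel~\cite{AW} showed that wave packets in the $ac$ spectrum of the Anderson model on a tree obey a ballistic lower bound, once one averages over both the time and the disorder. This leaves open whether an individual sample has an asymptotic speed, what that speed is, and whether states outside the $ac$ subspace can move ballistically. We answer these three questions here.

\subsection{Known bounds on the spread of wave packets}

Let $\T$ be a tree with a root $0$ and with degrees at most $K+1$, where $K\ge1$. On $\ell^2(\T)$ we consider the self-adjoint operator
\begin{equation}\label{eq:H}
(H\psi)(x)=-\sum_{y\sim x}a_{xy}\,\psi(y)+V(x)\psi(x),\qquad a_{xy}=a_{yx}\in(0,1],\quad V(x)\in\R .
\end{equation}
We write $U_t=e^{-itH}$ and $G(z)=(H-z)^{-1}$. The projections on the $ac$ and singular subspaces are $P_{ac}$ and $P_s$, and $\mu_\psi$ is the spectral measure of $\psi$. With $|x|=d(x,0)$, the time-averaged probability of remaining within distance $r$ of the root is
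\[
\widehat{\rm Pr}_{\psi,\eta}(|x|<r):=2\eta\int_0^\infty e^{-2\eta t}\sum_{|x|<r}|(U_t\psi)(x)|^2\,dt .
\]
Let $X$ be multiplication by $|x|$. The radial current $J:=i[H,X]$ has norm at most $K+1$, and on the domain of $X$
\begin{equation}\label{eq:W}
U_t^*XU_t=X+tW_t,\qquad W_t:=\frac1t\int_0^tU_s^*JU_s\,ds .
\end{equation}
The strong limit of $W_t$, if there is one, is the asymptotic speed. The following is known.

\begin{enumerate}
\item The motion is never faster than ballistic (see Appendix~\ref{app:cone}). By a theorem of Simon~\cite{Si90}, pure point spectrum excludes ballistic motion. That theorem does not cover singular continuous spectrum.

\item For weak independent disorder on the Bethe lattice, Klein~\cite{K96} proved ballistic growth of the averaged mean square displacement. Klein and Sadel~\cite{KS} extended this to the Bethe strip.

\item The closest earlier result is that of \cite{AW}. It concerns the rooted tree with branching number $K\ge2$ and $a\equiv1$. The potential is independent and identically distributed (iid), with a bounded density, a finite moment of order larger than $12$, and a further regularity property. For $\psi=f(H)\delta_0$, with $f$ supported in the $ac$ spectrum, the bound stated there is
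\begin{equation}\label{eq:AW}
\E\big[\widehat{\rm Pr}_{\psi,\eta}(|x|<b/\eta)\big]\le C(f)\,b+o(1)\qquad(\eta\downarrow0).
\end{equation}
Much has been learned about the presence and location of $ac$ spectrum on random trees \cite{AW13,AB,AL,DS,JL}. To our knowledge, \eqref{eq:AW} has remained the strongest dynamical statement which applies throughout that spectrum.

\item On $\Z$ a non-zero asymptotic velocity is known to exist for periodic operators~\cite{DLY} and for classes of limit-periodic~\cite{F} and quasi-periodic~\cite{GK} ones; see also \cite{ZZ} and the survey \cite{DMY}. We know of no such result for general ergodic operators with $ac$ spectrum.
\end{enumerate}

\subsection{Statement of the main results}

We take the rooted weighted tree $(\T,0,a,V)$ to be random. A measurable function of the weighted tree and of some of its vertices is called \emph{covariant} if it is invariant under isomorphisms and does not depend on the root. We assume:
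\begin{enumerate}
\item[A1.] (Unimodularity.) Every covariant $F\ge0$ obeys the mass transport principle
\[
\E\sum_xF(0,x)=\E\sum_xF(x,0).
\]
\item[A2.] (Ergodicity.) Events which do not depend on the root have probability $0$ or $1$.
\end{enumerate}
These conditions hold for every iid potential on the Bethe lattice, that is, on the $(K+1)$-regular tree, and more generally for every automorphism-invariant ergodic law of $(a,V)$ there. They also hold for ergodic Jacobi matrices on $\Z$, for universal covers of finite graphs, and for unimodular Galton--Watson trees of bounded degree conditioned to be infinite. Under A1, a property which holds almost surely at the root holds almost surely at all vertices. See \cite{AlLy} for this background.

For a directed edge $e=(x,y)$ let $\bar e=(y,x)$. The \emph{branch} $\T_e$ is the component of $y$ after the edge is deleted. Let $H_e$ be the restriction of $H$ to $\ell^2(\T_e)$, and $\Gamma_e(z):=\langle\delta_y,(H_e-z)^{-1}\delta_y\rangle$. The transmission probability of the edge and the $ac$ density of states are
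\[
\tau_e(z):=\frac{4a_e^2\,\Im\Gamma_e(z)\,\Im\Gamma_{\bar e}(z)}{|1-a_e^2\Gamma_e(z)\Gamma_{\bar e}(z)|^2}\in[0,1],\qquad
\rho(E):=\frac1\pi\,\E\big[\Im G(0,0;E+i0)\big].
\]
As in \cite{AW}, we use the support $\sigma_{ac}:=\{E:\rho(E)>0\}$ of the $ac$ spectrum. We define, for almost every $E$,
\begin{equation}\label{eq:v}
v(E):=\frac{1}{2\pi\rho(E)}\;\E\Big[\sum_{x\sim0}\tau_{(0,x)}(E+i0)\Big]\quad\text{on }\sigma_{ac},\qquad v(E):=0\quad\text{elsewhere}.
\end{equation}

\begin{theorem}\label{thm:main}
Assume {\rm A1--2}. Then $0\le v\le2\sqrt K$, and the following hold.
\begin{enumerate}
\item[(i)] Almost surely, for all $\psi\in\ell^2(\T)$,
\begin{equation}\label{eq:main}
\lim_{t\to\infty}W_t\psi=v(H)P_{ac}\psi .
\end{equation}
\item[(ii)] If $\T$ has at least two ends, then $v(E)>0$ for almost every $E\in\sigma_{ac}$. The limit in \eqref{eq:main} then vanishes if and only if $\psi$ lies in the singular subspace.
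\item[(iii)] Almost surely, \eqref{eq:main} also holds for each branch operator $H_e$, with the same function $v$, for all $\psi$ in the $ac$ subspace of $H_e$.
\end{enumerate}
\end{theorem}

The rooted tree of \cite{AW} is a branch of the Bethe lattice, so part (iii) covers the setting of \eqref{eq:AW}. That inequality can now be replaced by a limit law.

\begin{corollary}\label{cor:law}
Almost surely, for all $\psi$ as in {\rm(i)} or {\rm(iii)} and all bounded continuous $F$,
\begin{equation}\label{eq:law}
\lim_{t\to\infty}\sum_xF\big(|x|/t\big)\,|(U_t\psi)(x)|^2=F(0)\|P_s\psi\|^2+\int F(v(E))\,\mu_{P_{ac}\psi}(dE).
\end{equation}
For finitely supported $\psi$ one may also take $F(r)=r^\beta$ with any $\beta>0$. If $\T$ has at least two ends and $\psi=P_{ac}\psi$, then for all $b>0$
\begin{equation}\label{eq:abel}
\lim_{\eta\downarrow0}\widehat{\rm Pr}_{\psi,\eta}(|x|<b/\eta)=\int\big(1-e^{-2b/v(E)}\big)\,\mu_\psi(dE).
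\end{equation}
\end{corollary}

Our second result describes the function $v$ in the Anderson model. It holds at every strength of the disorder.

\begin{theorem}\label{thm:cont}
Let $\T$ be the Bethe lattice with $K\ge2$, let $a\equiv1$, and let $V$ be iid with a bounded density $\varrho$. Then $v$ has a version which is continuous on all of $\R$. In particular, $\sigma_{ac}$ agrees up to a null set with the open set $\OO=\{v>0\}$. The law of $\Gamma_e(z)$ extends continuously from $\C^+$ to $\C^+\cup\OO$.
\end{theorem}

We add some remarks on these statements.
\begin{enumerate}
\item For $V\equiv0$ on the Bethe lattice, $\tau_e=(4K-E^2)/((K+1)^2-E^2)$ and $\rho$ is the Kesten--McKay density. Formula \eqref{eq:v} then gives the group velocity $\sqrt{4K-E^2}$.

\item Equation \eqref{eq:abel} determines the best constant in \eqref{eq:AW}. It is finite if $f$ has compact support in $\OO$. It can be infinite if the support reaches a mobility edge, so \eqref{eq:AW} requires some restriction on $f$. This is shown in Appendix~\ref{app:const}.

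\item It is asked in \cite{AW} whether related operators, for instance with hopping amplitudes reaching down to zero, can have sub-ballistic states in the continuous spectrum. Under the hypothesis of (ii), $ac$ states are never sub-ballistic, and singular continuous states always have speed zero.

\item For a bounded ergodic potential on $\Z$ with $a\equiv1$, Kotani theory~\cite{Si83} gives $\tau_e=1$ on $\sigma_{ac}$, so $v=1/(\pi\rho)$. By the Kato--Rosenblum theorem $U_t^*\operatorname{sgn}(x)U_t$ converges strongly on the $ac$ subspace. Hence the signed position also has an asymptotic velocity, of modulus $v(H)P_{ac}$. In the terminology of \cite{DMY}, $ac$ spectrum implies strong ballistic transport for all these operators.

\item Two points are not settled here. On a one-ended tree $v\equiv0$, so nothing moves ballistically, but we do not decide whether such a tree can carry $ac$ spectrum. On a branch we treat only the $ac$ states.
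\end{enumerate}

\section{Proof of the convergence to an asymptotic speed}

\subsection{The speed as a ratio of flux and density}

Throughout, $z=E+i\eta$ with $\eta>0$. For $e=(x,y)$ we write $e\to e'$, and call $e'$ a successor of $e$, if $e'=(y,y')$ with $y'\ne x$. The resolvent identity gives the standard relations
\begin{equation}\label{eq:rec}
\frac1{\Gamma_e}=V(y)-z-\sum_{e':\,e\to e'}a_{e'}^2\Gamma_{e'},\qquad
G(y,y)=\frac{\Gamma_e}{1-a_e^2\Gamma_e\Gamma_{\bar e}},
\end{equation}
and, if $e$ points away from the root,
\begin{equation}\label{eq:fact}
G(y,0)=a_e\Gamma_e\,G(x,0),\qquad
\eta\sum_{y'\in\T_e}|G(y',0)|^2=a_e^2\,\Im\Gamma_e\,|G(x,0)|^2 .
\end{equation}

We call an energy $E$ \emph{regular} if the following hold as $\eta\downarrow0$:
\begin{itemize}
\item almost surely all $\Gamma_e(z)$ and $G(x,x;z)$ have finite non-zero limits;
\item almost surely $\eta\|G(z)P_s\delta_0\|^2\to0$;
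\item the Poisson integral of $\rho$ at $z$ tends to $\rho(E)<\infty$.
\end{itemize}
By the boundary theory of Herglotz functions and Fubini's theorem, almost every $E$ is regular. We set $v=0$ at the other energies. At a regular $E$, Green functions without an argument denote boundary values, and
\[
u(x):=G(x,0;E+i0).
\]
This function solves $(H-E)u=\delta_0$ pointwise. Its \emph{flux} through an outward edge $e=(x,y)$ is $\phi_e:=a_e^2\,\Im\Gamma_e\,|u(x)|^2$ (cf.~\cite{MD}). By \eqref{eq:rec} and \eqref{eq:fact} the flux is conserved, and it splits among the successors $e'$ in proportion to $a_{e'}^2\Im\Gamma_{e'}$.

Formula \eqref{eq:v} is the ratio of the mean current of this wave to its mean density. A particle with that speed reaches $x$ at time $|x|/v$, so the effect of $\eta$ should be to damp $u(x)$ by the factor $e^{-\eta|x|/v}$. The main step of the proof confirms this.

\begin{theorem}\label{thm:green}
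Let $E$ be regular with $v=v(E)>0$. Then almost surely, as $\eta\downarrow0$,
\begin{equation}\label{eq:green}
\eta^{1/2}\big\|G(z)\delta_0-e^{-\eta X/v}u\big\|\to0,\qquad
\eta^{3/2}\big\|G(z)(J-v)G(z)\delta_0\big\|\to0 .
\end{equation}
\end{theorem}

Two further statements are needed.

\begin{lemma}\label{lem:open}
Let $\T$ have at least two ends, and let $E$ be regular with $\rho(E)>0$. Then almost surely $\Im\Gamma_e>0$ for exactly those $e$ whose branch is infinite.
\end{lemma}

\begin{theorem}\label{thm:zero}
Let $P_0:=1-1_{\{v>0\}}(H)P_{ac}$. Then almost surely $W_tP_0\delta_0\to0$.
\end{theorem}

We first derive Theorem~\ref{thm:main} from these three statements. Section~\ref{sec:corr} reduces Theorem~\ref{thm:green} to the existence of an approximate corrector. That existence and Lemma~\ref{lem:open} are proved in Section~\ref{sec:exist}, and Theorem~\ref{thm:zero} is proved in Section~\ref{sec:zero}.

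\subsection{Conditional proof of Theorem~\ref{thm:main}}

We use a consequence of the finite speed of propagation, which is derived in Appendix~\ref{app:cone}. There is a constant $c=c(K)$ such that, for every operator of the form \eqref{eq:H},
\begin{equation}\label{eq:Y}
Y_t:=U_t^*\min\{X/t,c\}\,U_t\qquad\text{satisfies}\qquad Y_t-W_t\to0\quad\text{strongly}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bound $v\le2\sqrt K$ is part of Lemma~\ref{lem:m} below.

(i) Let $\psi=(1-P_0)\delta_0$. Then $\psi=\chi(H)\delta_0$ for an indicator function $\chi$ which equals $1_{\{v>0\}}$ almost everywhere. The function
\[
\Phi(t):=t\,U_t(W_t-v(H))\psi=\int_0^tU_{t-s}(J-v(H))U_s\psi\,ds
\]
is a convolution, and $\int_0^\infty e^{izt}U_t\,dt=-iG(z)$. Plancherel's identity gives
\begin{equation}\label{eq:planch}
\eta^3\int_0^\infty e^{-2\eta t}\|\Phi(t)\|^2dt=\frac1{2\pi}\int\eta^3\big\|G(z)(J-v(H))G(z)\psi\big\|^2dE .
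\end{equation}
For every bounded Borel function $f$ and almost every $E$,
\[
\eta\,\|G(z)(f(H)-f(E))\delta_0\|^2=\int\frac{\eta\,|f(E')-f(E)|^2}{(E'-E)^2+\eta^2}\,\mu_{\delta_0}(dE')\to0 .
\]
To see this, expand the square and apply Fatou's theorem on Poisson integrals to each term. Taking $f=\chi$ and $f=v\chi$, we get
\[
(J-v(H))G(z)\psi=\chi(E)\,(J-v(E))G(z)\delta_0+o(\eta^{-1/2}).
\]
By Theorem~\ref{thm:green} and Fubini's theorem, almost surely the integrand on the right of \eqref{eq:planch} tends to zero for almost every $E$. It is bounded by a constant times $\eta\|G(z)\psi\|^2$, which converges in $L^1(dE)$ because $\mu_\psi$ is absolutely continuous. Hence \eqref{eq:planch} tends to zero.

The function $\|\Phi(t)\|=\|t(W_t-v(H))\psi\|$ is Lipschitz. Suppose that $\|\Phi(t_n)\|\ge\varepsilon t_n$ along a sequence $t_n\to\infty$. Then $\|\Phi\|\ge\varepsilon t_n/2$ on $[t_n,(1+\delta)t_n]$ for a fixed $\delta>0$, and \eqref{eq:planch} stays away from zero along $\eta=1/t_n$. This contradiction shows that $W_t\psi\to v(H)\psi$.

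Together with Theorem~\ref{thm:zero}, this proves \eqref{eq:main} for $\delta_0$. By A1 it holds almost surely for every $\delta_x$, with distances measured from $x$. Moving the base point changes $X$ by a bounded operator, and so changes $W_t$ by $O(1/t)$ in norm. Since $W_t$ is uniformly bounded, \eqref{eq:main} follows for all $\psi$.

(ii) The tree has edges both of whose branches are infinite, and by A1 such an edge is attached to the root with positive probability. By Lemma~\ref{lem:open} it has $\tau_e>0$, so $v(E)>0$. The mean of $\mu_{P_{ac}\delta_0}$ is $\rho(E)\,dE$, which therefore gives no weight to $\{v=0\}$. Hence $P_0=P_s$ almost surely.

(iii) The operator $H'=H_e\oplus H_{\bar e}$ differs from $H$ by rank two. By the Kato--Rosenblum theorem \cite[Thm.~XI.8]{RS}, the limit $\Omega\psi=\lim_{t\to\infty}U_t^*U_t'\psi$ exists for $\psi$ in the $ac$ subspace of $H'$. The map $\Omega$ intertwines $H'$ and $H$, and its range lies in the $ac$ subspace of $H$. By (i) and \eqref{eq:Y}, up to errors which vanish in norm,
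\[
\min\{X/t,c\}\,U_t'\psi\approx U_tY_t\Omega\psi\approx U_t\,v(H)\Omega\psi=U_t\Omega\,v(H')\psi\approx U_t'\,v(H')\psi .
\]
Now apply \eqref{eq:Y} to $H_e$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:law}]
The operators $Y_t$ are uniformly bounded and converge strongly to $v(H)P_{ac}$ on the subspace in question, which the limit preserves. Hence $F(Y_t)\psi\to F(v(H)P_{ac})\psi$. The region $|x|>ct$ is negligible, by \eqref{eq:tail} for finitely supported $\psi$, and by approximation for general $\psi$ when $F$ is bounded. This proves \eqref{eq:law}.

For \eqref{eq:abel}, substitute $s=2\eta t$. By \eqref{eq:law} the weight of the region $|x|/t<2b/s$ tends to $\mu_\psi(\{v<2b/s\})$ for all but countably many $s$. Integrate this against $e^{-s}ds$.
\end{proof}

\subsection{The use of an approximate corrector}\label{sec:corr}

Fix a regular $E$ with $\rho(E)>0$. We study the environment as it is seen by the wave $u$, in the spirit of the corrector method for random walks~\cite{KV}. Transfer operators like the $Q$ below, with invariant measures built from $\Im\Gamma$, were used by Anantharaman and Sabri~\cite{AS} in their work on quantum ergodicity.

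For $e=(x,y)$ put
\[
S_e:=\frac{\Im\Gamma_e}{|\Gamma_e|^2}=\sum_{e':\,e\to e'}a_{e'}^2\Im\Gamma_{e'},\qquad
w_e:=a_e^2\,|G(y,y)|^2\,\Im\Gamma_{\bar e}.
\]
On covariant functions of a directed edge we define a measure $m$ and two operators:
\begin{gather*}
m(F):=\E\sum_{x\sim0}w_{(x,0)}F(x,0),\\
(QF)(e):=\sum_{e':\,e\to e'}a_{e'}^2|\Gamma_{e'}|^2F(e'),\qquad
(Rh)(e'):=\frac1{S_{\bar e'}}\sum_{e:\,e\to e'}a_e^2\,\Im\Gamma_{\bar e}\;h(e).
\end{gather*}
The function $Rh$ is defined where $w_{e'}>0$, hence $m$-almost everywhere.

\begin{lemma}\label{lem:m}
One has $R1=1$, $QS=S$, and $m(h\,QF)=m(F\,Rh)$ for all $F,h\ge0$. In particular $Q$ is a positive contraction of $L^1(m)$. Moreover,
\begin{equation}\label{eq:m}
m(1)=\pi\rho(E),\qquad v(E)=\frac{2m(S)}{m(1)},\qquad m(S^2)\le m(|\Gamma|^{-2})\le K\,m(1),
\end{equation}
and therefore $v(E)\le2\sqrt K$.
\end{lemma}

\begin{proof}
The first two identities restate the two expressions for $S$. If $e\to e'=(y,y')$, then \eqref{eq:rec} gives $G(y,y)\Gamma_{e'}=G(y',y')\Gamma_{\bar e'}$. Hence
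\[
w_e\,a_{e'}^2|\Gamma_{e'}|^2=w_{e'}\,\frac{a_e^2\Im\Gamma_{\bar e}}{S_{\bar e'}}
\]
if $w_{e'}>0$, and the left side vanishes otherwise. Summing and applying A1 gives the duality.

By \eqref{eq:rec}, $\sum_{x\sim y}w_{(x,y)}=\Im G(y,y)$ and $w_eS_e=\tau_e/4$. This gives the two equalities in \eqref{eq:m}. Finally, $S_e\le|\Gamma_e|^{-1}$, and for $e=(x,y)$ one has $w_e|\Gamma_e|^{-2}=a_e^2|G(x,x)|^2S_{\bar e}$. The sum of this expression over $y\sim x$ is at most $K\Im G(x,x)$. Apply A1 again.
\end{proof}

For $y\ne0$ let $e_y$ be the outward edge which ends at $y$. By \eqref{eq:fact}, the current acts on $u$ as multiplication by a covariant function:
\begin{equation}\label{eq:q}
(Ju)(y)=q(e_y)\,u(y),\qquad q(e):=i\Big(\frac1{\Gamma_e}-\sum_{e':\,e\to e'}a_{e'}^2\Gamma_{e'}\Big).
\end{equation}
Thus $q=i\big(1/\Gamma-Q(1/\overline\Gamma)\big)$. Since $(Q|\Gamma|^{-1})^2\le K\,Q1$, Lemma~\ref{lem:m} shows that $Q|\Gamma|^{-1}$ and $q$ belong to $L^2(m)$.

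Let $\mathcal D$ be the linear space of bounded covariant edge functions $\kappa$ with the following property: on $\{\kappa\ne0\}$ the function $|\Gamma_e|$ is bounded, and $\Gamma_e/\Gamma_e(E+i\eta)\to1$ uniformly as $\eta\downarrow0$. For such $\kappa$ the function $Q\kappa$ is bounded as well.

\begin{lemma}\label{lem:corr}
If $v=v(E)>0$, then $q-v$ lies in the closure of $(1-Q)\mathcal D$ in $L^2(m)$.
\end{lemma}

Finite branches have real $\Gamma_e$, so $v(E)>0$ forces $\T$ to have at least two ends. The union of the doubly infinite paths of such a tree is called its \emph{backbone}. It is a subtree without leaves, and the components of its complement are finite. By Lemma~\ref{lem:open}, $w_eS_e>0$ exactly on the backbone edges.

\begin{proof}[Proof of Theorem~\ref{thm:green}]
Put $\theta=e^{-\eta/v}$, $\Theta=\theta^X$, $g=G(z)\delta_0$ and $\xi=\Theta(J-v)u$. Note that $\eta\|g\|^2=\Im G(0,0;z)$ stays bounded. Using Lemma~\ref{lem:corr}, write
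\begin{equation}\label{eq:dec}
q-v=(1-Q)\kappa_j+r_j,\qquad\kappa_j\in\mathcal D,\quad m(|r_j|^2)\le4^{-j}.
\end{equation}

\emph{Step 1: a maximal inequality.} For $0\le F\in L^1(m)$ let
\[
F^\#:=\sup_{n\ge1}\frac1n\sum_{k<n}Q^kF,\qquad
N(F):=\limsup_{\eta\downarrow0}\ \eta\sum_{y\ne0}\theta^{2|y|}|u(y)|^2F(e_y).
\]
Hopf's maximal inequality~\cite{Kr} states that, for a positive $L^1$-contraction $Q$, the integral of a real $f\in L^1$ over $\{\sup_n\sum_{k<n}Q^kf>0\}$ is non-negative. For $f=F-\lambda S$ it gives, since $QS=S$,
\[
m\big(S\,1_{\{F^\#>\lambda S\}}\big)\le m(F)/\lambda .
\]
With the Borel--Cantelli lemma we conclude that almost surely $1^\#<\infty$ and $(|r_j|^2)^\#\to0$ on every backbone edge.

Consider the backbone edges $e_{y_1},\dots,e_{y_l}$ which leave the backbone vertex nearest to $0$. Their branches contain all but finitely many vertices. By \eqref{eq:fact}, the sum of $|u(y)|^2F(e_y)$ over the $k$th generation of the $i$th branch equals $|u(y_i)|^2(Q^kF)(e_{y_i})$. Summation by parts gives
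\[
N(F)\le\frac v2\sum_{i=1}^l|u(y_i)|^2F^\#(e_{y_i}).
\]
Hence, almost surely,
\begin{equation}\label{eq:N}
\|\Theta u\|=O(\eta^{-1/2}),\qquad\lim_{j\to\infty}N(|r_j|^2)=0 .
\end{equation}

\emph{Step 2: averaging.} We claim that
\begin{equation}\label{eq:avg}
\eta\,\langle\varphi,\xi\rangle\to0\qquad\text{for }\varphi=g\text{ and for }\varphi=\Theta u .
\end{equation}
In both cases $\|\varphi\|=O(\eta^{-1/2})$. Also $\varphi(y)=a_e\gamma_e\varphi(x)$ on outward edges $e=(x,y)$, where $\gamma_e=\Gamma_e(z)$ or $\gamma_e=\theta\Gamma_e$ respectively. Define
\[
\Lambda(F):=\eta\sum_{y\ne0}\overline{\varphi(y)}\,\theta^{|y|}u(y)\,F(e_y).
\]
By \eqref{eq:q}, $\eta\langle\varphi,\xi\rangle=\Lambda(q-v)+O(\eta)$. By the Cauchy--Schwarz inequality, $\limsup|\Lambda(r_j)|\le C\,N(|r_j|^2)^{1/2}$, with $C$ independent of $j$.

On an outward edge $e=(x,y)$,
\[
\overline{\varphi(x)}\,\theta^{|x|}u(x)\;a_e^2|\Gamma_e|^2=\overline{\varphi(y)}\,\theta^{|y|}u(y)\;\theta^{-1}\,\overline{\Gamma_e/\gamma_e}\,.
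\]
For $\kappa\in\mathcal D$ it follows that
\[
\Lambda((1-Q)\kappa)=\Lambda\big(\kappa\,(1-\theta^{-1}\overline{\Gamma/\gamma})\big)+O(\eta),
\]
where the error comes from the edges at the root. The argument of $\Lambda$ on the right tends to zero uniformly, so $\Lambda((1-Q)\kappa)\to0$. Now \eqref{eq:dec} and \eqref{eq:N} prove \eqref{eq:avg}.

\emph{Step 3: comparison.} Expanding $\theta^{\pm1}=1\mp\eta/v+O(\eta^2)$ in the kernel of $[H,\Theta]$, and using $(H-E)u=\delta_0$, we get
\[
(H-z)\Theta u=\delta_0+\frac{i\eta}v\,\xi+O(\eta^2\|\Theta u\|)
\]
in $\ell^2(\T)$. In particular $\Theta u$ lies in the domain of $H$. The difference $\Delta:=g-\Theta u$ has norm $O(\eta^{-1/2})$ and satisfies
\begin{equation}\label{eq:Delta}
(H-z)\Delta=-\frac{i\eta}v\,\xi+O(\eta^{3/2}).
\end{equation}
By \eqref{eq:avg},
\[
\eta\|\Delta\|^2=\big|\Im\langle\Delta,(H-z)\Delta\rangle\big|\le\frac\eta v\,|\langle\Delta,\xi\rangle|+O(\eta)\to0 .
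\]
This is the first assertion in \eqref{eq:green}. Applying $G(z)$ to \eqref{eq:Delta} now gives $\|G(z)\xi\|=o(\eta^{-3/2})$. The second assertion follows, because
\[
(J-v)g-\xi=(J-v)\Delta+[J,\Theta]u=o(\eta^{-1/2}).\qedhere
\]
\end{proof}

\subsection{Existence of the corrector}\label{sec:exist}

Trees with exactly two ends need a separate observation. Their backbone is a line. Suppose that the ends carry covariant labels $+$ and $-$, which may depend on $E$. Let $\phi_\pm$ be the fluxes through the two backbone edges which leave the backbone vertex nearest to $0$.

\begin{lemma}\label{lem:bal}
In this situation $\E\,\phi_+=\E\,\phi_-=\pi\rho(E)/2$ for every regular $E$.
\end{lemma}

\begin{proof}
Write $x\prec y$ if the backbone vertex nearest to $y$ lies strictly on the $+$ side of the one nearest to $x$. Let $G_{ac}=G(z)P_{ac}$. Its kernel is symmetric because $H$ is real, so A1 gives
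\[
\E\ \eta\sum_{y\succ0}|G_{ac}(y,0)|^2=\E\ \eta\sum_{y\prec0}|G_{ac}(y,0)|^2 .
\]
By \eqref{eq:fact} and the regularity of $E$, the two random variables tend almost surely to $\phi_+$ and $\phi_-$. Both are bounded by $\eta\|G_{ac}\delta_0\|^2$. This bound tends almost surely to $\Im G(0,0)=\phi_++\phi_-$. Its mean is $\pi$ times the Poisson integral of $\rho$, and so tends to $\pi\rho(E)$. It therefore converges in $L^1(\PP)$, and we may pass to the limit.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:open}]
Call $e$ \emph{open} if $\Im\Gamma_e>0$. By \eqref{eq:rec} an edge is open if and only if it has an open successor. Thus every open edge starts a ray of open edges, and all edges directed towards the end of such a ray are open. Since $\rho(E)>0$, A2 shows that open edges exist almost surely.

The edges which are open in both directions form a connected set $\mathcal C$. By A2 it is almost surely empty or almost surely non-empty.

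Suppose that $\mathcal C$ is non-empty, and let each vertex send unit mass to the nearest vertex of $\mathcal C$. By A1 no vertex receives infinite mass, so the components of the complement of $\mathcal C$ are finite. An edge with an infinite branch then lies in $\mathcal C$ or points towards it, and is open. This is the claim.

Suppose that $\mathcal C$ is empty. Then all open rays lead to the same end, since the path between two different such ends would lie in $\mathcal C$. Let each backbone vertex send unit mass to its neighbor in the direction of that end. A vertex of backbone degree $k\ge2$ receives mass $k-1$. By A1, $k=2$ everywhere, so $\T$ has two ends. Label the selected end by $+$. Then $\phi_-=0$, which contradicts Lemma~\ref{lem:bal}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:corr}]
Let $h\in L^2(m)$ satisfy $m(h\,(1-Q)\kappa)=0$ for all $\kappa\in\mathcal D$. We must show that $m(h\,(q-v))=0$, and we may assume that $h$ is real.

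By duality, $m(\kappa\,(h-Rh))=0$ for all $\kappa\in\mathcal D$. By Egorov's theorem the sets whose indicators lie in $\mathcal D$ exhaust $m$. Hence $Rh=h$. A second use of the duality gives
\[
m(hq)=i\,m\big(h\,(1/\Gamma-1/\overline\Gamma)\big)=2m(Sh).
\]
In view of \eqref{eq:m}, it remains to prove that
\begin{equation}\label{eq:goal}
m(Sh)\,m(1)=m(S)\,m(h).
\end{equation}

Let $\Psi(s)=\sqrt{1+s^2}$. Jensen's inequality gives $R\Psi(h)\ge\Psi(h)$, whereas
\[
m(S\,R\Psi(h))=m(\Psi(h)\,QS)=m(S\,\Psi(h))<\infty .
\]
So Jensen's inequality is an equality on backbone edges. By strict convexity, $h(e)=h(e')$ whenever $e\to e'$ are both in the backbone. The remaining edges with $w_e>0$ point away from the backbone. On them the equation $h=Rh$ determines $h$ from its backbone values, by induction on the distance.

Suppose that some vertex has backbone degree at least three. Then $h$ has a common value on all backbone edges which enter or leave that vertex, and hence on all backbone edges. By A2 this value is non-random. Thus $h$ is constant and \eqref{eq:goal} holds.

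Otherwise $\T$ has two ends, and $h$ takes one value on each orientation of the backbone. By A2 the unordered pair of values is non-random. If they agree, $h$ is again constant. If not, we may add a constant to $h$ and rescale it so that the values are $1$ and $0$. Label by $+$ the end towards which the edges with $h=1$ point.

On the backbone $h(e)+h(\bar e)=1$, and $w_eS_e=\tau_e/4$ does not depend on the orientation. So A1 gives $m(Sh)=m(S)/2$. Next, the weights in $R$ are the proportions in which a flux splits. Therefore $h(e)$ is the fraction of a flux entering $\T_{\bar e}$ which goes to the end $-$. Since $w_{(x,0)}=\phi_{(0,x)}$, Lemma~\ref{lem:bal} gives $m(h)=\E\,\phi_-=m(1)/2$. This proves \eqref{eq:goal}.
\end{proof}

\section{Absence of ballistic transport without transmission}\label{sec:zero}

For an operator $B$ let $\langle B\rangle_L:=L^{-1}\int_0^LU_s^*BU_s\,ds$. The current through $e=(x,y)$ is
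\[
j_e:=i[H,1_{\T_e}]=ia_e\big(|\delta_y\rangle\langle\delta_x|-|\delta_x\rangle\langle\delta_y|\big),
\]
and $J$ is the sum of $j_e$ over the outward edges. We first show that each of these currents averages to zero on the range of $P_0$, in the trace norm $\|\cdot\|_1$. The first half of the argument follows the proof of Kac's theorem on the simplicity of singular spectrum~\cite{Kac}.

\begin{lemma}\label{lem:edge}
Almost surely, $\|\langle j_e\rangle_LP_0\|_1\to0$ as $L\to\infty$, for every edge $e$.
\end{lemma}

\begin{proof}
Let $G_2(z)$ be the $2\times2$ block of $G(z)$ on $\{x,y\}$. Its inverse has diagonal entries $1/\Gamma_{\bar e}$ and $1/\Gamma_e$, and off-diagonal entries $-a_e$. It follows that
\[
\det\Im G_2(z)=\frac{\tau_e(z)}{4a_e^2}\le\frac1{4a_e^2}.
\]
Let $\mu=\mu_{\delta_x}+\mu_{\delta_y}$. The matrix spectral measure of $(\delta_x,\delta_y)$ has a real symmetric density $M(E)$ with respect to $\mu$. For $\mu$-almost every $E$ it is the limit of $\Im G_2/\Tr\Im G_2$ as $\eta\downarrow0$.

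On the singular part of $\mu$ the trace diverges, so $\det M=0$ there. Almost surely, on the $ac$ part of $\mu$ within $\{v=0\}$ the trace has a positive limit and $\tau_e\to0$, so again $\det M=0$. On both parts $M$ is thus the projection on a real unit vector $(f_1(E),f_2(E))$. With $\zeta:=P_0(f_1(H)\delta_x+f_2(H)\delta_y)$ we obtain
\begin{equation}\label{eq:rank}
P_0\delta_x=f_1(H)\zeta,\qquad P_0\delta_y=f_2(H)\zeta .
\end{equation}

Let $\mathcal N$ be the space of trace class operators $B$ with $\|\langle B\rangle_L\|_1\to0$. It is closed in the trace norm. For every trace class $B$ it contains $[U_s,B]$, since
\[
\|\langle[U_s,B]\rangle_L\|_1\le2|s|\,\|B\|_1/L .
\]
The functions $f$ with $[f(H),B]\in\mathcal N$ form a linear space which is closed under bounded pointwise limits. As it contains the exponentials, it contains all bounded Borel functions.

The projection $P_0$ is such a function of $H$, so $j_eP_0\equiv P_0j_eP_0$ modulo $\mathcal N$. With $Z=|\zeta\rangle\langle\zeta|$, \eqref{eq:rank} gives
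\[
P_0j_eP_0=ia_e\big(f_2(H)Zf_1(H)-f_1(H)Zf_2(H)\big).
\]
Both terms in the bracket are congruent to $f_1(H)f_2(H)Z$. Hence $j_eP_0\in\mathcal N$.
\end{proof}

To sum over the edges we use a maximal inequality. The essentially bounded covariant operators form a von Neumann algebra $\mathcal M$, on which $\tr B:=\E\langle\delta_0,B\delta_0\rangle$ is a faithful normal tracial state \cite[Sec.~5]{AlLy}. Yeadon's theorem~\cite{Ye} states the following. If $\alpha$ is a trace-preserving automorphism of $\mathcal M$, $0\le B\in\mathcal M$ and $\varepsilon>0$, then there is a projection $p\in\mathcal M$ with
\begin{equation}\label{eq:yeadon}
\tr(1-p)\le\frac{c_0}{\varepsilon}\tr B,\qquad p\,\Big(\frac1n\sum_{k<n}\alpha^k(B)\Big)\,p\le\varepsilon\quad\text{for all }n\ge1,
\end{equation}
where $c_0$ is a universal constant.

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
The operator $W_L$ depends on the root through the orientation of the edges. Since $j_{\bar e}=-j_e$, it is dominated by a covariant operator:
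\[
W_L\le C_L:=\sum_e|\langle j_e\rangle_L| ,
\]
where the sum runs over unoriented edges.

To see that $C_L$ is bounded, let $\omega_e$ be multiplication by $(2K)^{-d(\cdot,e)}$. By \eqref{eq:cone}, $\|\langle j_e\rangle_L\,\omega_e^{-1}\|\le c_L$ with a non-random constant $c_L$. Thus $\langle j_e\rangle_L^2\le c_L^2\omega_e^2$. The square root is operator monotone, so $C_L\le c_L\sum_e\omega_e\le2(K+1)c_L$.

Let $B_L:=P_0C_LP_0\in\mathcal M$. By A1, Lemma~\ref{lem:edge} and the bound $\|j_e\|_1\le2$,
\[
\tr B_L=\frac12\,\E\sum_{x\sim0}\Tr\big(P_0|\langle j_{(0,x)}\rangle_L|P_0\big)\le\frac12\,\E\sum_{x\sim0}\|\langle j_{(0,x)}\rangle_LP_0\|_1\ \to\ 0\qquad(L\to\infty).
\]
With $\alpha(B)=U_L^*BU_L$ one has $P_0W_{nL}P_0\le n^{-1}\sum_{k<n}\alpha^k(B_L)$. Moreover $\|W_t-W_{nL}\|=O(1/n)$ for $|t-nL|\le L$. For $\psi=P_0\delta_0$, \eqref{eq:yeadon} therefore gives
\[
\limsup_{t\to\infty}\langle\psi,W_t\psi\rangle\le\varepsilon+2(K+1)\|(1-p)\delta_0\|,\qquad
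\E\|(1-p)\delta_0\|^2\le\frac{c_0}\varepsilon\tr B_L .
\]
Letting $L\to\infty$ and then $\varepsilon\downarrow0$, we find that the upper limit is almost surely at most zero. Finally, $0\le Y_t\le c$ implies $\|Y_t\psi\|^2\le c\,\langle\psi,Y_t\psi\rangle$. By \eqref{eq:Y}, $Y_t\psi\to0$ and hence $W_t\psi\to0$.
\end{proof}

\section{Continuity of the speed in the Anderson model}

In this section the hypotheses of Theorem~\ref{thm:cont} are in force. Let $\nu_z$ be the law of $\Gamma_e(z)$, viewed as a measure on the closed upper half-plane. It solves the distributional equation
\begin{equation}\label{eq:rde}
\gamma\ \overset{d}{=}\ \Big(V-z-\sum_{j=1}^K\gamma_j\Big)^{-1},
\end{equation}
where the $\gamma_j$ are copies of $\gamma$ and all variables on the right are independent. Since $\PP(|\gamma|>r)\le2\|\varrho\|_\infty/r$, the family $(\nu_z)$ is tight.

For $E\in\R$ let $\mathcal L(E)$ be the set of weak limit points of $\nu_z$ as $z\to E$ within $\C^+$. Because $V$ has a density, each element of $\mathcal L(E)$ solves \eqref{eq:rde} at $z=E$. For such a solution $\PP(\Im\gamma=0)=\PP(\Im\gamma=0)^K$, which is the zero-one law of \cite{AW13}. So the solution is either \emph{real} or \emph{non-real}, the latter meaning that it is carried by $\C^+$.

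The next lemma uses the contraction of the hyperbolic distance under \eqref{eq:rde}, as in Froese, Hasler and Spitzer~\cite{FHS}. It also exploits a case of equality, in the manner of \cite{ASW}. Those works treat weak disorder. Here a symmetric weight makes the argument apply at any disorder.

\begin{lemma}\label{lem:unique}
For every $E\in\R$, the set $\mathcal L(E)$ contains at most one non-real law.
\end{lemma}

\begin{proof}
Let $\nu_{z_n}$ and $\nu_{\tilde z_n}$ have non-real limits, with $z_n,\tilde z_n\to E$. Along a subsequence, $(\Gamma_e(z_n),\Gamma_e(\tilde z_n))$ converges in law to a pair $(\gamma,\tilde\gamma)$. Take independent copies $(\gamma_j,\tilde\gamma_j)$, $0\le j\le K$, and an independent $V$. Set
\[
\beta=\Big(V-E-\sum_{j=1}^K\gamma_j\Big)^{-1},\qquad D=1-\gamma_0\beta,\qquad
g=\frac\beta D=\Big(V-E-\sum_{j=0}^K\gamma_j\Big)^{-1}.
\]
Define $\tilde\beta,\tilde D,\tilde g$ in the same way, with the same $V$. Then $(\beta,\tilde\beta)$ and $(\gamma_0,\tilde\gamma_0)$ are independent and have the same law. Put $\Delta_j=\gamma_j-\tilde\gamma_j$ and $s_j=(\Im\gamma_j\Im\tilde\gamma_j)^{1/2}$. Exchanging the two pairs gives
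\begin{equation}\label{eq:A}
A:=\E\,\frac{s_0\,|\beta-\tilde\beta|}{|D\tilde D|}=\E\,\frac{|\Delta_0|\,(\Im\beta\Im\tilde\beta)^{1/2}}{|D\tilde D|}.
\end{equation}

This quantity is finite. Indeed,
\[
\frac{|\beta|^2\Im\gamma_0}{|D|^2}\le\Im\frac\beta D,\qquad\frac{\Im\gamma_0}{|D|^2}\le\Im\frac{\gamma_0}D ,
\]
and both right sides have mean $\E\Im g\le\pi\|\varrho\|_\infty$. The same holds with tildes. Using $|\beta-\tilde\beta|\le|\beta|+|\tilde\beta|$ and the Cauchy--Schwarz inequality, we get $A\le2\pi\|\varrho\|_\infty$.

We have $\beta-\tilde\beta=\beta\tilde\beta\sum_{j\ge1}\Delta_j$ and, by Cauchy--Schwarz, $(\Im\beta\Im\tilde\beta)^{1/2}\ge|\beta\tilde\beta|\sum_{j\ge1}s_j$. Since $g$ and $\tilde g$ are symmetric in the indices $0,\dots,K$, \eqref{eq:A} yields
\[
A=\E\Big[|g\tilde g|\,s_0\,\Big|\sum_{j\ge1}\Delta_j\Big|\Big]\le K\,\E\big[|g\tilde g|\,s_0|\Delta_1|\big]=K\,\E\big[|g\tilde g|\,|\Delta_0|s_1\big]\le A .
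\]
So the triangle inequality for $\sum_{j\ge1}\Delta_j$ is almost surely an equality. As $K\ge2$, this implies $\Delta_1\overline{\Delta_2}\ge0$.

Suppose that $\PP(\Delta_1\ne0)>0$. By independence, all $\Delta_j$ then lie on one non-random ray from the origin. So does $\beta-\tilde\beta$, which has the same law. On the event $\Delta_1\ne0$ this forces $\beta\tilde\beta>0$. But a product of two numbers in $\C^+$ is never positive. Hence $\gamma=\tilde\gamma$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
Let $\OO$ be the set of $E$ for which $\mathcal L(E)$ contains a non-real law, and denote that law by $\nu_E$.

\emph{Step 1: $\OO$ is open.} The set $\mathcal L(E)$ is the decreasing intersection of the closures of $\{\nu_z:z\in\C^+,\ |z-E|<r\}$. These are compact and connected, so $\mathcal L(E)$ is connected. The real laws form a closed set, so by Lemma~\ref{lem:unique} the law $\nu_E$ is isolated in $\mathcal L(E)$. Hence $\mathcal L(E)=\{\nu_E\}$ for $E\in\OO$, that is, $\nu_z\to\nu_E$ as $z\to E$.

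For $E'$ near $E$, all of $\mathcal L(E')$ is then close to $\nu_E$, and so is non-real. Thus $\OO$ is open and $\nu$ is continuous on $\C^+\cup\OO$. For regular $E$ the law of $\Gamma_e(E+i0)$ belongs to $\mathcal L(E)$. A regular energy therefore lies in $\sigma_{ac}$ exactly if it lies in $\OO$.

\emph{Step 2: continuity on $\OO$.} The numerator in \eqref{eq:v} is the integral of a positive bounded continuous function on $\C^+\times\C^+$ against $\nu_E\otimes\nu_E$. Let $\mathsf P\varrho$ be the Poisson extension of $\varrho$, which is positive, bounded and continuous on $\C^+$. Integrating over $V(0)$ gives $\rho(E)=\E\,\mathsf P\varrho(E+\sum_{j=0}^K\gamma_j)$, with the $\gamma_j$ independent of law $\nu_E$. These expressions define a positive continuous version of $v$ on $\OO$. We extend it by zero.

\emph{Step 3: the boundary of $\OO$.} Let $E\in\OO$ tend to a point $E_0\notin\OO$. We must show that $v(E)\to0$, and by Step 2 we may take $E$ regular. All limit points of $\nu_E$ lie in $\mathcal L(E_0)$, so they are real and have no atom at zero. Let $\gamma,\beta$ be independent with law $\nu_E$. Then $1/\beta$ is tight, and $S:=-\Im(1/\beta)\to0$ in probability.

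Let $\E'$ denote the expectation tilted by the weight $|1/\beta-\gamma|^{-2}\,\Im\gamma$. By Lemma~\ref{lem:m}, $v(E)=2\,\E'S$ and $\E'|\beta|^{-2}\le K$. For $\varepsilon,r>0$ and $\mathcal B=\{S>\varepsilon,\ |\beta|^{-1}\le r\}$ it follows that
\begin{equation}\label{eq:edgebound}
v(E)/2\le\varepsilon+K/r+r\,\E'1_{\mathcal B}.
\end{equation}
On $\mathcal B$ one has $|1/\beta-\gamma|\ge\max\{\varepsilon,|\gamma|-r\}\ge c_1(1+|\gamma|)$, with $c_1=c_1(\varepsilon,r)>0$. Everywhere, $|1/\beta-\gamma|\le(1+|\beta|^{-1})(1+|\gamma|)$. We use the first bound in the numerator of $\E'1_{\mathcal B}$ and the second in its denominator. By independence the factor $\E[(1+|\gamma|)^{-2}\Im\gamma]$ cancels, and
\[
\E'1_{\mathcal B}\le\frac{\PP(S>\varepsilon)}{c_1^2\ \E\big[(1+|\beta|^{-1})^{-2}\big]}\to0 .
\]
Since $\varepsilon$ and $r$ in \eqref{eq:edgebound} are arbitrary, $v(E)\to0$.
\end{proof}

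\appendix

\section{On the constant in the averaged bound}\label{app:const}

Consider the rooted tree of \cite{AW}, with a potential as in Theorem~\ref{thm:cont}. The mean spectral measure of $\delta_0$ has a bounded density, by the Wegner estimate. By Theorem~\ref{thm:cont}, on $\OO$ this density equals
\[
\rho_+(E):=\E\,\mathsf P\varrho\Big(E+\sum_{j=1}^K\gamma_j\Big),\qquad\gamma_j\text{ independent with law }\nu_E .
\]
This is also the mean density of the $ac$ part. So for $f\in L^2(\R)$ vanishing outside $\OO$, the state $\psi=f(H)\delta_0$ is almost surely $ac$. By \eqref{eq:abel} and dominated convergence,
\[
\lim_{\eta\downarrow0}\E\big[\widehat{\rm Pr}_{\psi,\eta}(|x|<b/\eta)\big]=\int\big(1-e^{-2b/v(E)}\big)\,|f(E)|^2\rho_+(E)\,dE .
\]
The quotient $(1-e^{-2b/v})/b$ increases to $2/v$ as $b\downarrow0$. The smallest constant with which \eqref{eq:AW} holds for all $b>0$ is therefore
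\begin{equation}\label{eq:best}
C(f)=2\int|f(E)|^2\,\frac{\rho_+(E)}{v(E)}\,dE .
\end{equation}
It is finite when $f$ has compact support in $\OO$.

Now let $\varrho$ be a Gaussian density of small variance, which satisfies the hypotheses of \cite{AW}. Then $\OO\ne\emptyset$ by Klein's theorem~\cite{K98}, and $\OO\ne\R$ by localization at extreme energies~\cite{AM}. So $\OO$ has a boundary point, at which $v$ tends to zero. Near that point $\rho_+$ is bounded below, because the laws $\nu_E$ are tight and $\mathsf P\varrho$ is positive and continuous on the closed half-plane. Hence \eqref{eq:best} is infinite for some $f\in L^2(\R)$ of bounded support which vanishes outside $\sigma_{ac}$.

In the arXiv version of \cite{AW}, \eqref{eq:AW} is stated with a finite constant for every $f\in L^2(\R)$ supported in $\sigma_{ac}$. The example shows that the finiteness of \eqref{eq:best} has to be added as a hypothesis. The proof there uses that $\Im\Gamma$ is unlikely to be small, uniformly in the energy. This uniformity holds on compact subsets of $\OO$, but fails at its boundary.

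\section{Consequences of the finite speed of propagation}\label{app:cone}

Equation \eqref{eq:W} follows by differentiating $U_t^*\min\{X,n\}U_t$, integrating, and letting $n\to\infty$. For every real potential and every $\lambda>0$ one has the bound \cite[App.~B]{AW}
\begin{equation}\label{eq:cone}
\sum_y|\langle\delta_y,U_t\delta_x\rangle|\,e^{\lambda d(x,y)}\le\exp\big((K+1)e^\lambda|t|\big).
\end{equation}
Take $\lambda=1$ and $c=3(K+1)$. Then for all $x$ and all $\beta\ge0$,
\begin{equation}\label{eq:tail}
\sum_{|y|>ct}|y|^\beta\,|(U_t\delta_x)(y)|^2\to0\qquad(t\to\infty).
\end{equation}
By \eqref{eq:W} and \eqref{eq:tail},
\[
(Y_t-W_t)\delta_x=t^{-1}X\delta_x-U_t^*\,(X/t-c)_+\,U_t\delta_x\to0 .
\]
Since $Y_t$ and $W_t$ are uniformly bounded, this proves \eqref{eq:Y}.

\begin{thebibliography}{99}\small

\bibitem{AL} A.~Aggarwal and P.~Lopatto, \emph{Mobility edge for the Anderson model on the Bethe lattice}, arXiv:2503.08949.

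\bibitem{AM} M.~Aizenman and S.~Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Commun. Math. Phys. \textbf{157}, 245--278 (1993).

\bibitem{ASW} M.~Aizenman, R.~Sims and S.~Warzel, \emph{Stability of the absolutely continuous spectrum of random Schr\"odinger operators on tree graphs}, Probab. Theory Relat. Fields \textbf{136}, 363--394 (2006).

\bibitem{AW} M.~Aizenman and S.~Warzel, \emph{Absolutely continuous spectrum implies ballistic transport for quantum particles in a random potential on tree graphs}, J. Math. Phys. \textbf{53}, 095205 (2012); arXiv:1202.3642.

\bibitem{AW13} M.~Aizenman and S.~Warzel, \emph{Resonant delocalization for random Schr\"odinger operators on tree graphs}, J. Eur. Math. Soc. \textbf{15}, 1167--1222 (2013).

\bibitem{AlLy} D.~Aldous and R.~Lyons, \emph{Processes on unimodular random networks}, Electron. J. Probab. \textbf{12}, 1454--1508 (2007).

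\bibitem{AS} N.~Anantharaman and M.~Sabri, \emph{Quantum ergodicity on graphs: from spectral to spatial delocalization}, Ann. of Math. \textbf{189}, 753--835 (2019).

\bibitem{AB} A.~Arras and C.~Bordenave, \emph{Existence of absolutely continuous spectrum for Galton--Watson random trees}, arXiv:2105.10177.

\bibitem{DLY} D.~Damanik, M.~Lukic and W.~Yessen, \emph{Quantum dynamics of periodic and limit-periodic Jacobi and block Jacobi matrices with applications to some quantum many body problems}, Commun. Math. Phys. \textbf{337}, 1535--1561 (2015).

\bibitem{DMY} D.~Damanik, T.~Malinovitch and G.~Young, \emph{What is ballistic transport?}, arXiv:2403.19618.

\bibitem{DS} R.~Drogin and C.~Smart, \emph{The regular tree Anderson model at low disorder}, arXiv:2511.10564.

\bibitem{F} J.~Fillman, \emph{Ballistic transport for limit-periodic Jacobi matrices with applications to quantum many-body problems}, Commun. Math. Phys. \textbf{350}, 1275--1297 (2017).

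\bibitem{FHS} R.~Froese, D.~Hasler and W.~Spitzer, \emph{Absolutely continuous spectrum for the Anderson model on a tree: a geometric proof of Klein's theorem}, Commun. Math. Phys. \textbf{269}, 239--257 (2007).

\bibitem{GK} L.~Ge and I.~Kachkovskiy, \emph{Ballistic transport for one-dimensional quasiperiodic Schr\"odinger operators}, arXiv:2009.02896.

\bibitem{JL} V.~Jak\v si\'c and Y.~Last, \emph{Extended states on the Bethe lattice revisited}, arXiv:2610.11611.

\bibitem{Kac} I.~S.~Kac, \emph{Spectral multiplicity of a second-order differential operator and expansion in eigenfunctions}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{27}, 1081--1112 (1963).

\bibitem{KV} C.~Kipnis and S.~R.~S.~Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Commun. Math. Phys. \textbf{104}, 1--19 (1986).

\bibitem{K96} A.~Klein, \emph{Spreading of wave packets in the Anderson model on the Bethe lattice}, Commun. Math. Phys. \textbf{177}, 755--773 (1996).

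\bibitem{K98} A.~Klein, \emph{Extended states in the Anderson model on the Bethe lattice}, Adv. Math. \textbf{133}, 163--184 (1998).

\bibitem{KS} A.~Klein and C.~Sadel, \emph{Ballistic behavior for random Schr\"odinger operators on the Bethe strip}, J. Spectr. Theory \textbf{1}, 409--442 (2011).

\bibitem{Kr} U.~Krengel, \emph{Ergodic Theorems}, de Gruyter, Berlin, 1985.

\bibitem{MD} J.~D.~Miller and B.~Derrida, \emph{Weak-disorder expansion for the Anderson model on a tree}, J. Stat. Phys. \textbf{75}, 357--388 (1994).

\bibitem{RS} M.~Reed and B.~Simon, \emph{Methods of Modern Mathematical Physics III: Scattering Theory}, Academic Press, New York, 1979.

\bibitem{Si83} B.~Simon, \emph{Kotani theory for one dimensional stochastic Jacobi matrices}, Commun. Math. Phys. \textbf{89}, 227--234 (1983).

\bibitem{Si90} B.~Simon, \emph{Absence of ballistic motion}, Commun. Math. Phys. \textbf{134}, 209--212 (1990).

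\bibitem{Ye} F.~J.~Yeadon, \emph{Ergodic theorems for semifinite von Neumann algebras I}, J. London Math. Soc. (2) \textbf{16}, 326--332 (1977).

\bibitem{ZZ} Z.~Zhang and Z.~Zhao, \emph{Ballistic transport and absolute continuity of one-frequency Schr\"odinger operators}, arXiv:1512.02195.

\end{thebibliography}

\end{document}
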